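\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Roman{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Quotients of harmonic functions]{Quotients of harmonic functions and regularity of the boundary}
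\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the higher order boundary Harnack principle, the quotient of two positive harmonic functions vanishing on a smooth boundary is as smooth as that boundary. Volberg asked whether, conversely, a quotient with analytic boundary values forces the boundary to be regular. For NTA domains in $\R^d$, $d\geq 2$, we prove the following.
\begin{enumerate}
\item At a point with one flat blow-up, we find the exact condition on the gradients under which $C^{k,\gamma}$, smooth or analytic quotients give a boundary of the same class. One quotient with transversal gradient suffices.
\item Given $d-1$ quotients with independent gradients, it is enough that one blow-up is a cone. In a Lipschitz domain, the singular set then has dimension less than $d-1$.
\item A boundary is $C^{k,\gamma}$ if and only if it admits $d-1$ independent quotients that are $C^{k,\gamma}$ up to the boundary. This is the converse of a theorem of De Silva and Savin.
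\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $u$ and $v>0$ be harmonic functions in a domain $\Om\subset\R^d$ that vanish on a portion $\Gamma$ of its boundary. This paper concerns what the values of $u/v$ on $\Gamma$ say about the shape of $\Gamma$. In the basic example $u$ and $v$ are Green functions with poles $p$ and $p_0$, and these values are the Radon--Nikodym derivative $d\omega^{p}/d\omega^{p_0}$ of two harmonic measures of the same domain.

Two other ways of reading regularity from harmonic measure are well understood. One compares it with surface measure \cite{AC81,Jer90,KT03}; see \cite{DR26} for recent work on Lipschitz domains. The other compares it with the harmonic measure of the exterior \cite{KT06,Eng16}. In the present problem both measures come from the same side, and most of the irregularity of the boundary cancels in their quotient. Indeed, Jerison and Kenig \cite{JK82} showed that $u/v$ is H\"older continuous in every nontangentially accessible (NTA) domain, fractal or not. For smoother domains there is the following result.

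\begin{theorem}[De Silva and Savin \cite{DS15}]\label{t:DS}
Let $k\geq1$, $0<\gamma<1$, and let $\Om$ be a $C^{k,\gamma}$ domain with $0\in\pa\Om$. If $u$ and $v>0$ are harmonic in $\Om\cap B(0,1)$ and vanish continuously on $\pa\Om\cap B(0,1)$, and $v=1$ at a fixed interior point, then
\[
\|u/v\|_{C^{k,\gamma}(\Om\cap B(0,1/2))}\leq C\|u\|_{L^\infty}.
\]
The constant depends on $\Om$ through its $C^{k,\gamma}$ character.
\end{theorem}

See \cite{TTV23,Zha23} for extensions. Volberg \cite{Vol22} raised the opposite question: if $u/v$ agrees on $\Gamma$ with a real analytic function $R$, must $\Gamma$ be regular? For a class of domains containing the NTA domains, he conjectured that either $u/v$ is constant or $\Gamma$ is analytic off a set of dimension $d-2$ \cite[Conjecture 1.3]{Vol22}. Vardakis and Volberg \cite{VV21} treated simply connected planar domains with $R=|A|^2$ and $A$ holomorphic, by reduction to Sakai's theorem on Schwarz functions \cite{Sak91}. Certain Cantor subsets of a line in the plane are treated in \cite{Vol22}. Both arguments rely on complex analysis, and we know of no earlier positive result for $d\geq3$.

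In higher dimensions the conjecture cannot hold as stated, for a simple reason.

\begin{example}\label{ex}
Let $1\leq m\leq d-2$ and $\Om=\R^m\times D$, where $D\subset\R^{d-m}$ is any NTA domain with $0\in\pa D$. Near the origin, let $v$ be a Green function of $D$, regarded as a function on $\Om$. Then $u_i=(2+x_i)v$ is positive and harmonic there for $1\leq i\leq m$, and $u_i/v$ is affine. However, $\pa D$ may be a snowflake, or a $C^1$ hypersurface that is nowhere $C^{1,\gamma}$.
\end{example}

We show that at flat points the degeneracy in this example is the only obstruction to regularity.

\subsection{A converse to the higher order boundary Harnack principle}
We work in the following setting.

\begin{definition}\label{d:conf}
Fix $0<\gamma<1$. A \emph{configuration} consists of an NTA domain $\Om\subset\R^d$, a ball $B$ centered at $\xi\in\pa\Om$, functions $v>0$ and $u_1,\dots,u_m$ that are harmonic in $\Om\cap B$ and vanish continuously on $\Gamma=\pa\Om\cap B$, and functions $R_1,\dots,R_m\in C^{1,\gamma}(B)$ such that
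\begin{equation}\label{e:trace}
\lim_{\Om\ni x\to\zeta}\frac{u_i(x)}{v(x)}=R_i(\zeta)\quad\text{for all }\zeta\in\Gamma.
\end{equation}
We set $V_\xi=\operatorname{span}\{\nabla R_1(\xi),\dots,\nabla R_m(\xi)\}$.

We say that $\Gamma$ is \emph{as smooth as $R$} at a point if, near that point, $\Om$ is the region above a $C^{1,\gamma}$ graph, and this graph is $C^{k,\gamma}$, $C^\infty$ or real analytic whenever all the $R_i$ are.
\end{definition}

Condition \eqref{e:trace} involves only boundary values. A \emph{blow-up} of $\Om$ at $\xi$ is a limit of $(\Om-\xi)/r_j$ with $r_j\to0$, in the sense of Section \ref{s:blow}.

\begin{main}\label{t:I}
Suppose that in a configuration some blow-up of $\Om$ at $\xi$ is a half-space, with boundary $T$. If $V_\xi$ is not a proper subspace of $T$, then $\Gamma$ is as smooth as $R$ at $\xi$.
\end{main}

Thus, in the situation of Volberg's question, $\Gamma$ is analytic near every point where it has a tangent plane that does not contain $\nabla R$. The hypothesis on $V_\xi$ is sharp: Example \ref{ex} realizes every nonzero proper subspace of $T$, and $u=v$ realizes the zero subspace. By Theorem \ref{t:DS}, the class $C^{k,\gamma}$ in the conclusion is sharp too.

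With $d-1$ independent quotients the condition on $V_\xi$ is automatic, and the flat blow-up can be deduced from weaker information. Put
\[
\Theta(x,r)=\inf_P\ \sup_{y\in\pa\Om\cap B(x,r)}\frac{\dist(y,P)}{r},
\]
where $P$ ranges over the hyperplanes through $x$.

\begin{main}\label{t:II}
Suppose that $\dim V_\xi\geq d-1$. Then $\Gamma$ is as smooth as $R$ at $\xi$ in each of the following cases.
\begin{enumerate}[(a)]
\item Some blow-up of $\Om$ at $\xi$ is a cone with vertex at the origin.
\item $\liminf_{r\to0}\Theta(\xi,r)<\delta_0$, where $\delta_0>0$ depends only on $d$, $\gamma$ and the NTA constant.
\item $d=2$ and $\Om$ is a quasidisk.
\item $u_i/v=R_i$ throughout $\Om\cap B$ for each $i$.
\end{enumerate}
\end{main}

No regularity of the cone is assumed in (a). This case covers every boundary point of a convex domain, of a $C^1$ domain or of a curvilinear Lipschitz polyhedron. Case (b) covers Reifenberg flat domains with small constant, whose boundaries need not be rectifiable. Case (d) yields a characterization with no geometric assumption beyond NTA.

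\begin{main}\label{t:III}
Let $\Om\subset\R^d$ be NTA, $\xi\in\pa\Om$, $k\geq1$ and $0<\gamma<1$. The following are equivalent.
\begin{enumerate}
\item $\Om$ is a $C^{k,\gamma}$ domain near $\xi$.
\item Near $\xi$ there are harmonic functions $v>0$ and $u_1,\dots,u_{d-1}$ in $\Om$, vanishing continuously on $\pa\Om$, such that the quotients $u_i/v$ extend to $C^{k,\gamma}$ functions with linearly independent gradients at $\xi$.
\end{enumerate}
\end{main}

\subsection{Boundaries of finite surface measure}
If $\Gamma$ has finite surface measure, flat blow-ups exist almost everywhere. This gives the next result, which applies in particular to all Lipschitz and chord-arc domains.

\begin{main}\label{t:IV}
Consider a configuration with $\cH^{d-1}(\Gamma)<\infty$, and let $S$ be the relatively closed set of points at which $\Gamma$ is not as smooth as $R$.
\begin{enumerate}
\item Each $\nabla R_i$ is tangent to $\Gamma$ at $\cH^{d-1}$-almost every point of $S$. If $R_i\in C^2$, then near each relative interior point of $S$ the domain is locally invariant under the flow of $\nabla R_i$.
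\item If the $\nabla R_i$ span a space of dimension at least $d-1$ at every point of $\Gamma$, then $\cH^{d-1}(S)=0$. If also $\cH^{d-1}(\Gamma\cap B(x,r))\leq C_0r^{d-1}$ for all $x$ and $r$, then $\dim_H S\leq d-1-\ve$. Here $\ve>0$ depends only on $d$, $\gamma$, $C_0$ and the NTA constant.
\end{enumerate}
\end{main}

For one analytic quotient, part (1) is a corrected form of the conjecture: on a dense open subset of $\Gamma$, the boundary is locally either analytic or a union of integral curves of $\nabla R$. We do not know whether the alternatives (a)--(d) can be dropped from Theorem \ref{t:II}, nor whether $S$ is always empty in Theorem \ref{t:IV}(2). Our proofs use exterior corkscrew balls, so they do not cover the one-sided NTA domains that are also allowed in \cite{Vol22}.

\medskip
\noindent{\bf Discussion of related results.}
The proofs rest on the function $w=(Rv-u)/2$, which appears in the planar argument of \cite{Vol22}. We blow it up together with the domain, using the compactness method of Kenig and Toro \cite{KT03,KT06}; see also \cite{AM19}. In the limit, $w$ vanishes outside the domain and $\Delta w$ is a directional derivative of $v$ in all of $\R^d$.

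Derivatives of solutions of the biharmonic obstacle problem satisfy an equation of this form. For that problem, Aleksanyan \cite{Ale19} proved that an NTA free boundary is $C^{1,\alpha}$ when the solution is almost one-dimensional. Section \ref{s:excess} shares with that paper the scheme of linearizing and improving the $L^2$ norm of a tangential gradient. Here, however, we have only the directions $\nabla R_i$, possibly just one, and they vary with the point. Section \ref{s:higher} uses the hodograph method of Kinderlehrer, Nirenberg and Spruck \cite{KNS78}. The test functions in Section \ref{s:global} are related to those of Payne, P\'olya and Weinberger \cite{PPW56}.

\section{Notation}

We write $x=(x',x_d)$, and $\nabla'$ and $\dv'$ act in $x'$. The last coordinate vector is $e_d$. For $b\in\R^d$ we put $b^*=(b',-b_d)$. For a unit vector $\nu$, $P_\nu$ is the orthogonal projection onto $\nu^\perp$. We set $B_r=B(0,r)$, $B_r^+=B_r\cap\{x_d>0\}$, $\delta(x)=\dist(x,\pa\Om)$ and
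\[
\|f\|_{x,r}=\Big(r^{-d}\int_{B(x,r)}|f|^2\Big)^{1/2},\qquad M(x,r)=\|\nabla v\|_{x,r}.
\]
The functions $v$ and $u_i$ are extended by zero outside $\Om$. They then belong to $W^{1,2}_{\rm loc}(B)$, since $v$ and $u_i^\pm$ are continuous and subharmonic. Unless we say otherwise, the constants in $\lesssim$ and $\approx$ depend on $d$, $\gamma$ and the NTA constant.

\section{NTA domains and blow-ups}\label{s:blow}

\subsection{Preliminaries}
A domain $\Om$ is \emph{NTA} with constant $\Lambda$ up to scale $r_0\in(0,\infty]$ if the following two conditions hold \cite{JK82}.
\begin{itemize}
\item For $x\in\pa\Om$ and $r<r_0$, each of $B(x,r)\cap\Om$ and $B(x,r)\setminus\Om$ contains a ball of radius $r/\Lambda$.
\item If $x,y\in\Om$, $k\geq1$ and $|x-y|<\min\{r_0,2^k\delta(x),2^k\delta(y)\}$, then $x$ and $y$ are joined by a chain of at most $\Lambda k$ balls in $\Om$, each with radius $\Lambda$-comparable to its distance from $\pa\Om$.
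\end{itemize}
The boundary of such a domain has Lebesgue measure zero, and nearby points $x,y\in\Om$ are joined in $\Om$ by a curve of length $\lesssim|x-y|$. The Carleson estimate of \cite[Section 4]{JK82}, together with the inequalities of Harnack, Caccioppoli and Poincar\'e, gives
\begin{equation}\label{e:doubling}
M(x,2r)\approx M(x,r)\approx r^{-1}\sup_{B(x,r)}v
\end{equation}
for $x\in\Gamma$ and $r$ small compared with $r_0$ and $\dist(x,\pa B)$.

\begin{lemma}\label{l:hardy}
Let $x\in\pa\Om$ and $r<r_0$. If $f\in W^{1,2}(B(x,3r))$ vanishes almost everywhere outside $\Om$, then
\[
\|f/\delta\|_{L^2(\Om\cap B(x,r))}\lesssim\|\nabla f\|_{L^2(B(x,3r))}.
\]
Every compactly supported $f\in W^{1,2}(\R^d)$ that vanishes almost everywhere outside $\Om$ belongs to $W_0^{1,2}(\Om)$.
\end{lemma}

\begin{proof}
For $y\in\Om\cap B(x,r)$, the function $f$ vanishes on a fixed fraction of $B(y,2\delta(y))$. As in \cite{Haj99}, $|f|/\delta$ is therefore bounded almost everywhere by a multiple of the maximal function of $|\nabla f|\one_{B(x,3r)}$. This proves the inequality. The last assertion follows by cutting $f$ off near $\pa\Om$.
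\end{proof}

\begin{lemma}\label{l:korn}
There is $L\geq2$ with the following property. If $x\in\Gamma$, $r$ is as in \eqref{e:doubling} and $|\nu|=1$, then for some $c\in\R$,
\[
\|\nabla v-c\nu\|_{L^2(\Om\cap B(x,r/L))}\lesssim\|P_\nu\nabla v\|_{L^2(B(x,r))}.
\]
\end{lemma}

\begin{proof}
We localize a weighted Poincar\'e inequality, as is done in \cite{AM19}. There is a uniform domain $D$, with controlled constants, such that $\Om\cap B(x,r/L)\subset D\subset\Om\cap B(x,r)$; see \cite[Lemma 6.3]{JK82}. By \cite[Theorem 1.3]{HS94},
\[
\inf_c\|f-c\|_{L^2(D)}\lesssim\|\dist(\cdot,\pa D)\nabla f\|_{L^2(D)}.
\]
Take $f=\pa_\nu v$. Since $\Delta v=0$, we have $|D^2v|\lesssim|\nabla P_\nu\nabla v|$. Now apply Caccioppoli's inequality to $P_\nu\nabla v$ on the Whitney cubes of $D$.
\end{proof}

\subsection{The auxiliary functions}
Let $\widetilde R_i$ be the Whitney extension of the $1$-jet of $R_i$ from a compact neighborhood of $\xi$ in $\Gamma$ \cite[Chapter VI]{Ste70}. It is of class $C^{1,\gamma}$. Near $\xi$ it agrees with $R_i$ to first order on $\Gamma$ and satisfies $|D^2\widetilde R_i|\leq C\delta^{\gamma-1}$. Define
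\[
w_i=\tfrac12(\widetilde R_iv-u_i).
\]

\begin{lemma}\label{l:w}
Assume that $|\nabla R_i(\xi)|\leq1$. Then $w_i\in W^{2,2}$ near $\xi$. For $x\in\Gamma$ close to $\xi$ and all sufficiently small $r$, uniformly in $x$,
\begin{align}
\|\Delta w_i-\nabla R_i(x)\cdot\nabla v\|_{x,r}&\leq Kr^\gamma M(x,r),\label{e:F}\\
\|\nabla w_i\|_{x,r}&\leq C_1rM(x,r).\label{e:growth}
\end{align}
Here $K$ depends on the configuration, while $C_1$ depends only on $d$ and $\Lambda$.
\end{lemma}

\begin{proof}
We drop the index $i$. In $\Om$ we have $\Delta w=g$, where $g=\nabla\widetilde R\cdot\nabla v+\frac12v\Delta\widetilde R$. On $\Om\cap B(x,r)$,
\[
|g-\nabla R(x)\cdot\nabla v|\leq Cr^\gamma(|\nabla v|+v/\delta).
\]
By Lemma \ref{l:hardy} and \eqref{e:doubling}, both $w\in W^{2,2}$ and \eqref{e:F} follow once we show that the distribution $\mu=\Delta w-g\one_\Om$, which is supported on $\Gamma$, is zero.

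Fix $\ve>0$ and let $z=\ve v\pm w$. By \eqref{e:trace}, $z>0$ in $\Om\cap U$ for some neighborhood $U$ of the relevant part of $\Gamma$. Let $0\leq\phi\in C_c^\infty(U)$, test the equation $\Delta z=\pm g$ in $\Om$ with $\phi\min(z/s,1)$, and let $s\to0$. This gives
\[
-\int\nabla z\cdot\nabla\phi\geq\pm\int_\Om g\phi.
\]
Thus $\ve\Delta v\pm\mu\geq0$ for every $\ve>0$, and so $\mu=0$.

Next, for each $\eta>0$ there is $C_\eta$ such that
\[
\|\nabla f\|_{L^2(B_1)}\leq\eta\|\nabla f\|_{L^2(B_2)}+C_\eta\|\Delta f\|_{L^2(B_2)}
\]
whenever $f$ vanishes on a ball of radius $1/\Lambda$ in $B_1$. Otherwise interior $W^{2,2}$ estimates and compactness would produce a nonzero harmonic function in $B_2$ that vanishes on a ball. Put $A(r)=\|\nabla w\|_{x,r}/(rM(x,r))$. For small $r$ we have $\|\Delta w\|_{x,2r}\leq3M(x,2r)$. Taking $\eta$ small and using \eqref{e:doubling}, we get $A(r)\leq\frac12A(2r)+C(d,\Lambda)$. Iteration proves \eqref{e:growth}.
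\end{proof}

Suppose that $V_\xi\neq\{0\}$. Taking linear combinations of the pairs $(u_i,R_i)$ and discarding some of them, we may assume that the $\nabla R_i(\xi)$ form an orthonormal basis of $V_\xi$. Now change variables by $x\mapsto\xi+tx$ and divide $u_i$ and $R_i$ by $t$. If $t$ is small, the new configuration has $\xi=0$ and satisfies the following:
\begin{itemize}
\item $|\nabla R_i(x)-\nabla R_i(y)|\leq|x-y|^\gamma/(2d)$ in $B_1$, so the $\nabla R_i$ are uniformly independent there;
\item \eqref{e:doubling}, Lemma \ref{l:korn}, \eqref{e:growth}, and \eqref{e:F} with $K=1$ hold for all $x\in\Gamma\cap B_1$ and $r\leq1$, and $r_0>1$.
\end{itemize}
We call such a configuration \emph{normalized}.

\subsection{The blow-up lemma}
We say that domains converge if their closures, complements and boundaries converge locally in the Hausdorff sense.

\begin{definition}
A \emph{global solution} with directions $b_1,\dots,b_m\in\R^d$ consists of the following:
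\begin{itemize}
\item an NTA domain $\Om$ with $r_0=\infty$ and $0\in\pa\Om$;
\item a continuous function $v$, positive and harmonic in $\Om$ and zero outside;
\item functions $w_i\in W^{2,2}_{\rm loc}(\R^d)$ that vanish outside $\Om$ and satisfy
\end{itemize}
\begin{equation}\label{e:global}
\Delta w_i=b_i\cdot\nabla v\ \text{ in }\R^d,\qquad\|\nabla w_i\|_{0,r}\leq C_1rM(0,r)\ \text{ for }r>0.
\end{equation}
\end{definition}

By the boundary Harnack principle \cite{JK82}, $\Om$ determines $v$ up to a constant factor. In turn $v$ and $b_i$ determine $w_i$, because an entire harmonic function that vanishes on a ball is zero. In particular, if $\Om=\{x\cdot\nu>0\}$, then
\begin{equation}\label{e:half}
v=c\,(x\cdot\nu)^+,\qquad\nabla w_i=(b_i\cdot\nu)\,v\,\nu.
\end{equation}

\begin{lemma}\label{l:blow}
Take a sequence of normalized configurations with the same $\Lambda$ and $\gamma$, boundary points $x_j\in B_1$, and radii $r_j\to0$. Rescale the $j$-th configuration by
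\[
\Om_j=\frac{\Om-x_j}{r_j},\qquad v^j(x)=\frac{v(x_j+r_jx)}{r_jM(x_j,r_j)},\qquad w_i^j(x)=\frac{w_i(x_j+r_jx)}{r_j^2M(x_j,r_j)}.
\]
Then a subsequence converges to a global solution $(\Om_\infty,v^\infty,w_i^\infty)$ with directions $b_i=\lim\nabla R_i(x_j)$. The functions converge strongly in $W^{1,2}_{\rm loc}$, and $v^j$ converges locally uniformly. The same holds for rescalings of a global solution about the origin.
\end{lemma}

\begin{proof}
The convergence of the domains to an NTA domain, and the locally uniform convergence of $v^j$, are standard; see \cite[Section 4]{KT03}, and \cite[Section 4]{AM19} for a more general setting. They follow from the corkscrew and chain conditions, \eqref{e:doubling}, and the boundary H\"older estimate. The convergence of $v^j$ is strong in $W^{1,2}_{\rm loc}$ because $2\int\phi|\nabla v^j|^2=\int(v^j)^2\Delta\phi$ for every test function $\phi$.

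By \eqref{e:doubling}--\eqref{e:growth} and Poincar\'e's inequality, $w_i^j$ and $\Delta w_i^j$ are bounded in $L^2_{\rm loc}$. Hence $w_i^j$ is bounded in $W^{2,2}_{\rm loc}$, and \eqref{e:F} and \eqref{e:growth} give \eqref{e:global} in the limit.
\end{proof}

\section{Decay of the excess}\label{s:excess}

All configurations in this section are normalized. For $x\in\Gamma$ and $|\nu|=1$, put $b_i=\nabla R_i(x)$ and define
\[
X_i=\nabla w_i-(b_i\cdot\nu)\,v\,\nu,\qquad
E(x,r,\nu)=\frac{\|P_\nu\nabla v\|_{x,r}+r^{-1}\sum_i\|X_i\|_{x,r}}{M(x,r)}.
\]
The excess $E$ is also defined for global solutions. It is invariant under the rescaling in Lemma \ref{l:blow}, it is continuous under the convergence there, and it vanishes for \eqref{e:half}. We also set
\[
q(b,\nu)=\min_{\tau\perp\nu,\ |\tau|=1}\ \sum_i\big((b_i\cdot\tau)^2+(b_i\cdot\nu)^2\big).
\]
Then $q(b,\nu)=0$ exactly when the $b_i$ span a proper subspace of $\nu^\perp$. For $\nu=e_d$, the number $q$ is the least eigenvalue of the $(d-1)\times(d-1)$ matrix
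\begin{equation}\label{e:Q}
Q=\sum_i\big(b_i'\otimes b_i'+b_{i,d}^2\,I\big).
\end{equation}
Fix $q_0>0$ and $\beta=(1+\gamma)/2$. Constants in this section may depend on $q_0$.

\begin{lemma}\label{l:decay}
There are $\theta,\ve_0\in(0,1)$ and $C$ with the following property. Let $x\in\Gamma\cap B_1$, $r\leq\ve_0$, $q(\nabla R(x),\nu)\geq q_0$ and $E=E(x,r,\nu)\leq\ve_0$. Then there is a unit vector $\tilde\nu$ such that
\[
|\tilde\nu-\nu|\leq CE,\qquad E(x,\theta r,\tilde\nu)\leq\theta^\beta E+Cr^\gamma.
\]
\end{lemma}

\begin{proof}
If $r^\gamma\geq\ve_0E$, we take $\tilde\nu=\nu$ and use \eqref{e:doubling}. It therefore suffices to find $\theta$ and $C_2$ with the following property. For any sequence of data with $E_j\to0$ and $r_j^\gamma/E_j\to0$, there are, along a subsequence, unit vectors $\tilde\nu_j$ with
\begin{equation}\label{e:goal}
|\tilde\nu_j-\nu_j|\leq C_2E_j,\qquad E(x_j,\theta r_j,\tilde\nu_j)\leq\theta^\beta E_j.
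\end{equation}

\emph{Step 1: linearization.}
Rescale as in Lemma \ref{l:blow} and rotate so that $\nu_j=e_d$. The limit satisfies $\nabla'v^\infty=0$ in $B_1$, and hence everywhere, since $\Om_\infty$ is connected. As $E$ is even in $\nu$, we may assume that $\Om_\infty=\{x_d>0\}$. Then $v^\infty=cx_d^+$, where $c>0$ is a dimensional constant.

Let $\rho=1/L$. By Lemma \ref{l:korn} there are $c_j\to c$ such that the fields
\[
a^j=E_j^{-1}(\nabla v^j-c_je_d)\one_{\Om_j}
\]
satisfy $\|a^j\|_{L^2(B_\rho)}\lesssim1$. A subsequence converges weakly in $L^2(B_\rho)$, and locally smoothly in $B_\rho^+$, to a field $a$. This field vanishes for $x_d<0$ and is the gradient of a harmonic function in $B_\rho^+$.

Let $b_i^j=\nabla R_i(x_j)\to b_i$ and $X_i^j=E_j^{-1}(\nabla w_i^j-b^j_{i,d}v^je_d)$. Omitting the indices $i$ and $j$, we have for $k,l<d$
\begin{equation}\label{e:divcurl}
\dv X=b'\cdot a'+F,\qquad\pa_dX_k-\pa_kX_d=b_da_k,\qquad\pa_lX_k=\pa_kX_l.
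\end{equation}
Here $\|F\|_{L^2(B_1)}\leq r_j^\gamma/E_j\to0$ by \eqref{e:F}. Thus $X_i^j$, its divergence and its curl are bounded in $L^2(B_1)$, and so $\|X_i^j\|_{W^{1,2}(B_\rho)}\lesssim1$. A subsequence converges strongly in $L^2(B_\rho)$ to a field $X_i\in W^{1,2}(B_\rho)$. It vanishes for $x_d<0$ and satisfies \eqref{e:divcurl} with $F=0$.

\emph{Step 2: the limit is smooth up to $\{x_d=0\}$.}
Let $y=\sum_ib_i^*\cdot X_i$. Insert \eqref{e:divcurl} into the identity
\[
\Delta X_k=\pa_k\dv X+\sum_l\pa_l(\pa_lX_k-\pa_kX_l).
\]
The two terms containing $\pa_d(b'\cdot a')$ cancel, and we obtain
\begin{equation}\label{e:y}
\Delta y=\dv'(Qa')\quad\text{in the whole ball }B_\rho.
\end{equation}
Only tangential derivatives occur on the right. Hence a mollification of $y$ in $x'$ has Laplacian in $L^2$ and belongs to $W^{2,2}_{\rm loc}$. It vanishes for $x_d<0$ and is biharmonic for $x_d>0$, so it solves the biharmonic Dirichlet problem with zero data on $\{x_d=0\}$. Local boundary estimates \cite{ADN64} bound each of its derivatives on $B_{\rho/2}^+$ by a multiple of $\|y\|_{W^{1,2}(B_\rho)}\lesssim1$. The same bounds therefore hold for $y$.

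In $B_\rho^+$, differentiating \eqref{e:y} gives
\[
\dv'(Q\nabla'a_k)=\pa_k\Delta y,\qquad1\leq k\leq d.
\]
Since $Q\geq q_0I$, we may apply interior estimates on each horizontal slice and integrate in $x_d$. This bounds all tangential derivatives of $a$ in $L^2$ of a smaller half-cylinder. Harmonicity of $a$ then bounds the remaining derivatives. Now $X_i$ has smooth Laplacian there and zero trace on $\{x_d=0\}$. Consequently $a$ and $X_i$ have $C^2$ norm $\lesssim1$ on $B^+_{\rho/8}$.

Put $p=(a'(0),0)$. The tangential derivatives of $X_i$ vanish at $0$, and \eqref{e:divcurl} determines its normal derivative. So in $B^+_{\rho/8}$,
\begin{equation}\label{e:taylor}
a'=p'+O(|x|),\qquad X_i=x_d\big(b_{i,d}\,p+(b_i\cdot p)e_d\big)+O(|x|^2).
\end{equation}

\emph{Step 3: $(a^j)'\to a'$ strongly in $L^2(B_{\rho/2})$.}
The field $a^j$ has zero divergence and curl in $\Om_j\cap B_\rho$. Hence, for each $k$ and each vector field $Y\in W^{1,2}_0(\Om_j\cap B_\rho)$,
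\[
\int\Big(a_k^j\dv Y+\sum_la_l^j(\pa_lY_k-\pa_kY_l)\Big)=0.
\]
By Lemma \ref{l:hardy} we may take $Y=\psi X_i^j$ with $0\leq\psi\in C_c^\infty(B_\rho)$. Multiply by the $k$-th component of $(b_i^j)^*$ and sum over $k$. By \eqref{e:divcurl}, the terms containing neither $F$ nor $\nabla\psi$ add up to $\psi$ times
\[
(b'\cdot a'-b_da_d)\,b'\cdot a'+b_da_d\,b'\cdot a'+b_d^2|a'|^2=(b'\cdot a')^2+b_d^2|a'|^2.
\]
Summing over $i$ and using $\|a^j\|_{L^2}\lesssim1$, we get
\[
\limsup_j\int\psi|(a^j)'|^2\lesssim\sum_i\big\||\nabla\psi|X_i\big\|_{L^2}.
\]
Choose $\psi=\chi(x)\chi_1(x_d/t)$. Here $\chi$ is a fixed cutoff equal to $1$ on $B_{\rho/2}$, while $\chi_1=1$ on $(-\infty,1]$ and $\chi_1=0$ on $[2,\infty)$. Since $X_i$ vanishes for $x_d<0$, the right side is at most
\[
C\sum_i\|\nabla X_i\|_{L^2(B_\rho\cap\{0<x_d<2t\})},
\]
which tends to zero with $t$. On $B_{\rho/2}\cap\{x_d\geq t\}$ the convergence is uniform. This proves the claim.

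\emph{Step 4: the new direction.}
Let $\tilde\nu_j$ be the unit vector in the direction of $c_je_d+E_jp$. Then $\tilde\nu_j=e_d+E_jp/c+o(E_j)$, and
\[
E_j^{-1}P_{\tilde\nu_j}\nabla v^j=P_{\tilde\nu_j}(a^j-p\one_{\Om_j})\longrightarrow(a',0)-p\one_{\{x_d>0\}}
\]
in $L^2(B_{\rho/2})$ by Step 3. Since $v^j\to cx_d^+$, we also have, in the same norm,
\[
E_j^{-1}\big(\nabla w_i^j-(b_i^j\cdot\tilde\nu_j)v^j\tilde\nu_j\big)\longrightarrow X_i-x_d^+\big(b_{i,d}\,p+(b_i\cdot p)e_d\big).
\]
Finally $\|\nabla v^j\|_{0,\theta}\to1$. By \eqref{e:taylor}, for $\theta\leq\rho/8$,
\[
\limsup_jE_j^{-1}E(x_j,\theta r_j,\tilde\nu_j)\leq C\theta,
\]
with $C$ independent of the sequence. Choosing $\theta$ with $C\theta<\theta^\beta$ gives \eqref{e:goal}.
\end{proof}

\begin{proposition}\label{p:eps}
There is $\ve_1>0$ with the following property. Suppose that $x_0\in\Gamma\cap B_{1/2}$, $r\leq\ve_1$, $q(\nabla R(x_0),\nu_0)\geq2q_0$ and $E(x_0,r,\nu_0)\leq\ve_1$. Then $\Om$ is a $C^{1,\gamma}$ domain near each point of $\Gamma\cap B(x_0,r/4)$.
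\end{proposition}

\begin{proof}
Let $x\in\Gamma\cap B(x_0,r/2)$ and $s_k=\theta^kr/2$. By \eqref{e:doubling}, $E(x,s_0,\nu_0)\lesssim\ve_1^\gamma$. Iterating Lemma \ref{l:decay}, and using $\beta>\gamma$, we find unit vectors $\nu_k$ with
\[
E(x,s_k,\nu_k)+|\nu_{k+1}-\nu_k|\lesssim\ve_1^\gamma\theta^{k\gamma}.
\]
For small $\ve_1$ these bounds keep the hypotheses of that lemma valid at each step. Lemma \ref{l:korn} gives vectors $g_k$ such that
\[
\|(\nabla v-g_k)\one_\Om\|_{x,s_k/L}\lesssim\ve_1^\gamma\theta^{k\gamma}M(x,s_k).
\]
By \eqref{e:doubling} and the corkscrew condition, $|g_k|\approx M(x,s_k)$ and $|g_{k+1}-g_k|\lesssim\ve_1^\gamma\theta^{k\gamma}|g_k|$. Hence $g_k$ converges to a vector $g(x)$ with $|g(x)|\approx M_0:=M(x_0,r)$, and
\[
\|(\nabla v-g(x))\one_\Om\|_{x,s}\lesssim M_0(s/r)^\gamma\quad\text{for }s\leq r/(2L).
\]

Comparing these estimates at nearby centers shows that $g\in C^\gamma$. If $y\in\Om$ is close to $\Gamma\cap B(x_0,r/4)$ and $x$ is a nearest boundary point, interior estimates give
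\[
|\nabla v(y)-g(x)|+\delta(y)|D^2v(y)|\lesssim M_0(\delta(y)/r)^\gamma.
\]
So $\nabla v$ is $C^\gamma$ up to the boundary, where it does not vanish. Since $\Om$ is locally quasiconvex, Whitney's theorem extends $v|_{\overline\Om}$ locally to a $C^{1,\gamma}$ function $\tilde v$ with nonzero gradient. Locally the set $\{\tilde v>0\}$ is connected, contains $\Om$ and misses $\pa\Om$. It therefore coincides with $\Om$.
\end{proof}

\begin{corollary}\label{c:flat}
In Lemma \ref{l:blow}, suppose that $x_j\in B_{1/2}$ and that some blow-up of $\Om_\infty$ at $0$ is a half-space whose normal $\nu$ satisfies $q(b,\nu)>0$. Then there is $s>0$ such that, for large $j$ in the subsequence, the $j$-th domain is $C^{1,\gamma}$ in $B(x_j,sr_j)$.
\end{corollary}

\begin{proof}
Take $q_0=q(b,\nu)/3$. By the last statement of Lemma \ref{l:blow} and \eqref{e:half}, the global solution has $E(0,4s,\nu)<\ve_1$ for some $s>0$. Hence $E(x_j,4sr_j,\nu)<\ve_1$ for large $j$, and Proposition \ref{p:eps} applies.
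\end{proof}

\section{Higher regularity}\label{s:higher}

We first record an estimate for the model system. In this section, constants may depend on all the data.

\begin{lemma}\label{l:schauder}
Let $Q$ be positive definite. Suppose that $U,Z\in C^{1,\gamma}(\overline{B_1^+})$ satisfy
\begin{equation}\label{e:model}
\begin{aligned}
&\Delta U=\dv F_1,\quad\Delta Z-2\dv'(Q\nabla'U)=\dv F_2&&\text{in }B_1^+,\\
&Z=0,\quad\pa_dZ=g&&\text{on }\{x_d=0\}.
\end{aligned}
\end{equation}
Then
\[
\|(U,Z)\|_{C^{1,\gamma}(B_{1/2}^+)}\lesssim\|(F_1,F_2,g)\|_{C^\gamma}+\|(U,Z)\|_{L^\infty}.
\]
The system satisfies the complementing condition of \cite{ADN64}.
\end{lemma}

\begin{proof}
The decaying solutions of the homogeneous equations with tangential frequency $\zeta\neq0$ and with $Z=0$ on the boundary are the multiples of
\[
U=e^{i\zeta\cdot x'-|\zeta|x_d},\qquad Z=\frac{Q\zeta\cdot\zeta}{|\zeta|}\,x_d\,U.
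\]
For this solution $\pa_dZ\neq0$ on the boundary, which is the complementing condition.

For the estimate, first subtract solutions of the two equations with zero Dirichlet data. By the scalar Schauder theory \cite[Section 8.11]{GT}, this reduces us to $F_1=F_2=0$. Let $\kappa$ be the trace of $U$ multiplied by a cutoff, and let $U_1$ be its Poisson extension. Let $Z_1=x_d\mathcal TU_1$, where $\mathcal T$ is the Fourier multiplier $Q\zeta\cdot\zeta/|\zeta|$. Both $U_1$ and $Z_1$ are bounded by $C\|\kappa\|_{L^\infty}$.

The pair $(U-U_1,Z-Z_1)$ solves the homogeneous equations with zero Dirichlet data where the cutoff equals $1$. It is thus smooth there, with bounds in terms of the supremum norms, and so is $\mathcal T\kappa-g$. Since $\mathcal T$ is elliptic of order one, we obtain a local $C^{1,\gamma}$ bound for $\kappa$. The scalar Dirichlet estimates finish the proof.
\end{proof}

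\begin{proposition}\label{p:higher}
Suppose that in a configuration $\Om$ is $C^{1,\gamma}$ near $\xi$, with inner normal $\nu$, and that $q(\nabla R(\xi),\nu(\xi))>0$. Then $\Gamma$ is as smooth as $R$ at $\xi$.
\end{proposition}

\begin{proof}
Let $R_i\in C^{k,\gamma}$ with $k\geq2$. Near $\xi$, the functions $v$ and $u_i$ are $C^{1,\gamma}$ up to $\Gamma$, and $\nabla v\neq0$ by Hopf's lemma. We may assume that $\xi=0$ and $\nabla v(0)=e_d$. Put $b_i=\nabla R_i(0)$, and let $Q$ be given by \eqref{e:Q}.

The field $Y_i=R_i\nabla v-\nabla u_i$ vanishes on $\Gamma$ by \eqref{e:trace}. In $\Om$ its components satisfy
\[
\Delta Y_{i,l}=2\dv(\pa_lv\,\nabla R_i)-\pa_lv\,\Delta R_i.
\]
So $Y_i$ is $C^{1,\gamma}$ up to $\Gamma$ by \cite[Section 8.11]{GT}. The function $f_i=R_iv-u_i$ has gradient $Y_i+v\nabla R_i$, which is $C^{1,\gamma}$ and vanishes on $\Gamma$. Hence on $\Gamma$,
\[
D^2f_i=(\Delta f_i)\,\nu\otimes\nu=2(\nabla R_i\cdot\nabla v)\,\nu\otimes\nu,
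\]
and therefore $\pa_\nu Y_i=\big(2(\nabla R_i\cdot\nu)\nu-\nabla R_i\big)\pa_\nu v$.

Let $y=\sum_ib_i^*\cdot Y_i-c_0v$, where $c_0$ is chosen so that $\nabla y(0)=0$. Then
\begin{equation}\label{e:system}
\begin{aligned}
&\Delta v=0,\quad\Delta y=\dv(A\nabla v)+h\cdot\nabla v&&\text{in }\Om,\\
&v=y=0,\quad\pa_\nu y=G(x,\nu)\,\pa_\nu v&&\text{on }\Gamma,
\end{aligned}
\end{equation}
where
\begin{gather*}
A=2\sum_i\big(\nabla R_i\otimes b_i^*+b_{i,d}^2I\big),\qquad h=-\sum_i(\Delta R_i)\,b_i^*,\\
G(x,\nu)=\sum_i\big(2(b_i^*\cdot\nu)(\nabla R_i(x)\cdot\nu)-b_i^*\cdot\nabla R_i(x)\big)-c_0.
\end{gather*}
The multiple of $I$ in $A$ has no effect, since $\Delta v=0$. We include it so that $\dv(A(0)\nabla\,\cdot\,)=2\dv'(Q\nabla'\,\cdot\,)$. Note that $A$ and $G$ are $C^{k-1,\gamma}$, and $h$ is $C^{k-2,\gamma}$. Moreover, the derivative of $G(0,\cdot)$ at $e_d$ in any direction $\tau\perp e_d$ is
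\begin{equation}\label{e:G}
2\sum_i\big((b_i\cdot\tau)b_{i,d}-b_{i,d}(b_i\cdot\tau)\big)=0.
\end{equation}

Introduce the coordinates $z=(x',v(x))$, and write $x_d=\phi(z)$ and $y(x)=\eta(z)$. Then $\nabla_x=J\nabla_z$, where $J$ is an analytic matrix function of $\nabla\phi$ that equals $I$ at the origin. With $\phi_d=\pa_d\phi$, system \eqref{e:system} becomes
\[
\dv(\phi_dJ^TJe_d)=0,\qquad\dv\big(\phi_dJ^T(J\nabla\eta-AJe_d)\big)=\phi_d\,h\cdot Je_d
\]
in a half-ball, with $\eta=0$ and $\pa_d\eta=G\big((z',\phi),Je_d/|Je_d|\big)$ on $\{z_d=0\}$. By \eqref{e:G} and $\nabla\eta(0)=0$, the principal part of its linearization at the origin is \eqref{e:model}. Here $U$ and $Z$ are the variations of $-\phi$ and $\eta$.

The tangential difference quotients of $(\phi,\eta)$ are bounded. They solve linear systems whose coefficients are uniformly $C^\gamma$ and, on a small half-ball, uniformly close to those of \eqref{e:model}. Their data are uniformly of the type in Lemma \ref{l:schauder}, since the difference quotient of a $C^\gamma$ function is a derivative of an average of its translates. Freezing coefficients in that lemma bounds the difference quotients in $C^{1,\gamma}$. The two equations can then be solved successively for $\pa_d^2\phi$ and $\pa_d^2\eta$. Thus $\phi,\eta\in C^{2,\gamma}$.

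Applying the same argument to tangential derivatives gives $\phi,\eta\in C^{k,\gamma}$. Since $\Gamma$ is the graph of $\phi(\cdot,0)$, it is $C^{k,\gamma}$. The hypothesis holds at all points near $\xi$, so this also settles the $C^\infty$ case.

If the $R_i$ are analytic, then $(\phi,\eta)$ is a smooth solution of an analytic elliptic system with analytic complementing boundary conditions. By Morrey's theorem such a solution is analytic up to the boundary; see \cite[Section 6.8]{Mor66} and \cite{KNS78}.
\end{proof}

\section{Proof of Theorem \ref{t:I}}

The hypothesis implies $V_\xi\neq\{0\}$, so we may normalize the configuration. Apply Lemma \ref{l:blow} with $x_j=0$, along a sequence of radii that produces the half-space. If $\nu$ is its normal, the hypothesis on $V_\xi$ says that $q(\nabla R(0),\nu)>0$. By Corollary \ref{c:flat}, $\Om$ is $C^{1,\gamma}$ near $0$. Its tangent plane at $0$ must be $T$, and Proposition \ref{p:higher} completes the proof. \qed

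\section{Global solutions}\label{s:global}

\subsection{Cones}

\begin{proposition}\label{p:cone}
Let $(\Om,v,w_i)$ be a global solution whose directions span a space of dimension at least $d-1$. If $\Om$ is a cone with vertex $0$, then it is a half-space.
\end{proposition}

\begin{proof}
Since $v$ is unique up to a factor, it is homogeneous of some degree $\alpha>0$. We write $v_e=e\cdot\nabla v$.

\emph{Step 1: the missing direction.}
After a rotation and a change of basis, $\Delta w_k=\pa_kv$ for $k<d$. For $k,l<d$, the function $\pa_lw_k-\pa_kw_l$ is entire harmonic and vanishes outside $\Om$, so it is zero. Hence there is a distribution $\Phi$ with $\pa_k\Phi=w_k$ for $k<d$. Then $\Delta\Phi-v$ depends only on $x_d$. Subtracting a second primitive of it, we obtain $\Delta\Phi=v$. In particular $\Phi\in W^{3,2}_{\rm loc}$.

On each component of $\R^d\setminus\overline\Om$, the function $\Phi$ is harmonic with $\nabla'\Phi=0$, so it is an affine function of $x_d$. Subtracting one such function, we make $\Phi$ vanish on one component, which is an open cone. Then $t^{-\alpha-2}\Phi(t\,\cdot)-\Phi$ is entire harmonic and vanishes on that cone. So $\Phi$ is homogeneous of degree $\alpha+2$. Being affine on the other components, it vanishes on them too.

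Thus, for every $e\in\R^d$, the function $w_e=e\cdot\nabla\Phi\in W^{2,2}_{\rm loc}$ is homogeneous of degree $\alpha+1$, vanishes outside $\Om$, and solves $\Delta w_e=v_e$.

\emph{Step 2: an identity on the sphere.}
Let $\bS$ be the unit sphere, and put
\[
\lambda(t)=t(t+d-2),\qquad\sigma=2\alpha+d-2,\qquad D_t(f,g)=\int_{\bS}\big(\nabla_{\bS}f\cdot\nabla_{\bS}g-\lambda(t)fg\big).
\]
By Lemma \ref{l:hardy}, the restrictions to $\bS$ of $v$, $w_e$ and $\pa_kw_e$ belong to $H=W_0^{1,2}(\Om\cap\bS)$.

Let $\chi\geq0$ be a nonzero radial test function supported away from $0$. Since $\pa_e(\chi w_e)\in W_0^{1,2}(\Om)$ and $v$ is harmonic in $\Om$,
\[
\int v_e\,\Delta(\chi w_e)=\int\nabla v\cdot\nabla\pa_e(\chi w_e)=0.
\]
In polar coordinates this reads $\int_{\bS}v_e\,(\Delta_{\bS}+\lambda(\alpha-1))w_e=0$. On the other hand, $(\Delta_{\bS}+\lambda(\alpha+1))w_e=v_e$ and $\lambda(\alpha+1)-\lambda(\alpha-1)=2\sigma$. Hence
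\begin{equation}\label{e:key}
-D_{\alpha+1}(w_e,w_e)=\int_{\bS}v_ew_e=\frac1{2\sigma}\int_{\bS}v_e^2.
\end{equation}

\emph{Step 3: $\alpha\leq1$.}
If $w$ is homogeneous of degree $\alpha+1$ and smooth away from $0$, integration by parts on $\bS$ gives
\[
\sum_kD_\alpha(\pa_kw,\pa_kw)=-\int_{\bS}\nabla w\cdot\nabla\Delta w=\int_{\bS}(\Delta w)^2-(\alpha+1)\sigma\int_{\bS}w\,\Delta w.
\]
The first and last expressions are continuous on $W^{2,2}(\bS)$, so they are also equal for $w=w_e$. By \eqref{e:key},
\[
\sum_kD_\alpha(\pa_kw_e,\pa_kw_e)=\frac{1-\alpha}{2}\int_{\bS}v_e^2.
\]
The form $D_\alpha$ is nonnegative on $H$, because $v$ is a positive Dirichlet eigenfunction with eigenvalue $\lambda(\alpha)$. Choosing $e$ with $v_e\not\equiv0$ gives $\alpha\leq1$.

\emph{Step 4: a dimension count.}
The function $u_e=(e\cdot x)v-2w_e$ is homogeneous of degree $\alpha+1$, and $\Delta u_e=(e\cdot x)\Delta v$. It is thus harmonic in $\Om$, and $D_{\alpha+1}(u_e,\cdot)=0$ on $H$. So for $e,f\in\R^d$ and $z=u_e+w_f$, \eqref{e:key} gives
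\begin{equation}\label{e:neg}
D_{\alpha+1}(z,z)=-\frac1{2\sigma}\int_{\bS}v_f^2\leq0.
\end{equation}
Let $N$ be the space of pairs $(e,f)$ for which $z$ is orthogonal to the spherical harmonics of degrees $0$ and $1$. Then
\[
\dim N\geq2d-(d+1)=d-1.
\]
For $(e,f)\in N$ we have $\int_{\bS}|\nabla_{\bS}z|^2\geq\lambda(2)\int_{\bS}z^2$. Since $\alpha+1\leq2$, \eqref{e:neg} forces equality. So $z$ is a spherical harmonic of degree $2$. It vanishes on an open set, and hence $z=0$. Now \eqref{e:neg} gives $v_f=0$, so $w_f=0$ by uniqueness, and then $u_e=0$.

If $N$ contains a pair with $e\neq0$, then $(e\cdot x)\Delta v=0$. Since $\supp\Delta v=\pa\Om$, the boundary lies in a hyperplane, and $\Om$ is a half-space. Otherwise $v_f=0$ for all $f$ in a space of dimension $d-1$. Then $v$ is a function of one variable, and again $\Om$ is a half-space.
\end{proof}

\subsection{The plane}

\begin{proposition}\label{p:plane}
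Let $d=2$, and let $(\Om,v,w)$ be a global solution with direction $b\neq0$. If $\Om$ is the image of a half-plane under a quasiconformal map of $\mathbb C$, then $\Om$ is a half-plane.
\end{proposition}

\begin{proof}
We may assume that $b=(1,0)$. Let $\phi$ map the upper half-plane conformally onto $\Om$, fixing $\infty$. It extends quasiconformally to $\mathbb C$, so it has polynomial growth. After multiplying $v$ and $w$ by a constant, $v\circ\phi=\operatorname{Im}z$.

The function $u=x_1v-2w$ is continuous, vanishes outside $\Om$, and satisfies $\Delta u=x_1\Delta v$. It has polynomial growth by \eqref{e:doubling} and \eqref{e:global}. By reflection, $u\circ\phi=\operatorname{Im}F$ for a real polynomial $F$. Hence $u/v$ has the continuous boundary values $h=F'\circ\phi^{-1}$.

Near $\zeta\in\pa\Om$, the functions $\ve v\pm(u-h(\zeta)v)$ are nonnegative, and so they are subharmonic. It follows that $\Delta u=h\Delta v$. Thus $h=x_1$, that is, $\operatorname{Re}(\phi-F')=0$ on $\R$. A second reflection shows that $\phi$ is a polynomial. Being injective on a half-plane, it has degree at most $2$. If the degree were $2$, the complement of $\Om$ would have density zero at infinity, contrary to the exterior corkscrew condition. So $\phi$ is affine.
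\end{proof}

\section{Proofs of Theorems \ref{t:II} and \ref{t:III}}

\begin{proof}[Proof of Theorem \ref{t:II}]
Normalize the configuration. Since $\dim V_\xi\geq d-1$, we have $q(\nabla R(0),\nu)>0$ for every $\nu$. In cases (a), (c) and (d) we show that some blow-up is a half-space, so that Theorem \ref{t:I} applies.

In case (a) this follows from Lemma \ref{l:blow} and Proposition \ref{p:cone}. In case (c), compactness of normalized quasiconformal maps shows that each blow-up is a quasiconformal image of a half-plane, and we use Proposition \ref{p:plane}.

In case (d), $|w_i|=\frac12|\widetilde R_i-R_i|\,v\leq C\delta^{1+\gamma}v$. By \eqref{e:doubling}, every limit in Lemma \ref{l:blow} has $w_i^\infty=0$, and so $b_i\cdot\nabla v^\infty=0$. Hence $v^\infty$ is a function of one variable and $\Om_\infty$ is a half-space.

Finally, suppose that (b) fails for every $\delta_0$. Then there are normalized configurations with $m\geq d-1$, none as smooth as $R$ at $0$, and radii $r_j\to0$ with $\Theta(0,r_j)\to0$. The limit in Lemma \ref{l:blow} has $\pa\Om_\infty\cap B_1$ contained in a hyperplane. By the corkscrew conditions, $\Om_\infty\cap B_1$ is a half-ball. Corollary \ref{c:flat} and Proposition \ref{p:higher} now give a contradiction.
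\end{proof}

\begin{proof}[Proof of Theorem \ref{t:III}]
That (2) implies (1) is Theorem \ref{t:II}(d). Assume (1), with $\xi=0$ and inner normal $e_d$ there. In $B_2$, the domain $\Om/r$ lies above the graph of a function $g_r$, and $g_r\to0$ in $C^{1,\gamma}$ as $r\to0$.

Let $v^r$ and $u_i^r$, $i<d$, be harmonic in $(\Om/r)\cap B_1$ with boundary values $x_d-g_r(x')$ and $x_i(x_d-g_r(x'))$. By the maximum principle, $v^r-x_d\to0$ and $u_i^r-x_ix_d\to0$ uniformly. By Theorem \ref{t:DS}, the quotients $u_i^r/v^r$ are $C^{k,\gamma}$ up to the boundary in $B_{1/2}$, with $C^{1,\gamma}$ norms bounded independently of $r$. They converge to $x_i$ in the interior. So their gradients at $0$ converge to the first $d-1$ coordinate vectors, and are independent for small $r$.
\end{proof}

\section{Proof of Theorem \ref{t:IV}}

We use the structure theory of sets of finite perimeter \cite[Chapter 5]{EG}. The set $\Om$ has finite perimeter in $B$. By the corkscrew conditions, every point of $\Gamma$ belongs to its measure theoretic boundary. Hence $\cH^{d-1}$-almost every point of $\Gamma$ belongs to the reduced boundary. At such a point the rescaled domains converge to a half-space in $L^1_{\rm loc}$, and then also in the sense of Section \ref{s:blow}, again by the corkscrew conditions.

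By Theorem \ref{t:I}, a point $x$ of the reduced boundary can lie in $S$ only if $V_x$ is a proper subspace of the tangent plane. This proves the first assertions of (1) and (2). Near a relative interior point of $S$ we obtain $\nabla R_i\cdot D\one_\Om=0$ as measures. If $R_i\in C^2$, it follows that the local flow of $\nabla R_i$ preserves $\one_\Om$ almost everywhere. It therefore preserves $\Om$, which is the interior of the support of $\one_\Om$.

For the dimension bound, normalize at an arbitrary point of $\Gamma$. We claim that there is $c=c(d,\gamma,\Lambda,C_0)>0$ such that every ball $B(x,r)$ with $x\in\Gamma\cap B_{1/4}$ and $r<c$ contains a ball $B(y,cr)$ with $y\in\Gamma$ that misses $S$.

Suppose not, and apply Lemma \ref{l:blow} to counterexamples with $c=1/j$. The rescaled domains have uniformly bounded perimeter on each ball, so $\Om_\infty$ has locally finite perimeter. By the corkscrew conditions, its reduced boundary contains a point $y\in B_{1/2}$. Choose boundary points $y_j$ of the $j$-th domain with $(y_j-x_j)/r_j\to y$. The limiting directions are independent and at least $d-1$ in number. Corollary \ref{c:flat}, applied with centers $y_j$, and Proposition \ref{p:higher} show that $B(y_j,sr_j)$ misses $S$ for a fixed $s>0$ and all large $j$. This contradiction proves the claim.

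By the relative isoperimetric inequality and the upper bound on $\cH^{d-1}$, the set $\Gamma$ is locally Ahlfors $(d-1)$-regular. The claim says that $S$ is porous in it. Iterating over a geometric sequence of scales gives
\[
\cH^{d-1}\big(\{x\in\Gamma\cap B_{1/8}:\dist(x,S)<t\}\big)\leq Ct^\ve
\]
with $\ve=\ve(d,\gamma,\Lambda,C_0)>0$. Hence $\dim_H(S\cap B_{1/16})\leq d-1-\ve$. Countably many such neighborhoods cover $\Gamma$, and the proof is complete. \qed

\end{document}
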